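\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[Flows by powers of the $k$-th mean curvature]{The critical exponent for flows by powers of the $k$-th mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study closed, strictly convex hypersurfaces in $\mathbb{R}^{n+1}$ which contract with normal speed $E_k^\alpha$, where $E_k$ is the $k$-th mean curvature and $0<\alpha\leq 1$. Suppose that $k=2$ and $n \geq 3$, or that $k \geq 3$ and $n \geq k^2$. We prove that all such hypersurfaces shrink to round points if and only if $\alpha \geq \frac{1}{k}$. No pinching or symmetry is assumed. In particular, a conjecture of Alessandroni and Sinestrari on flows by powers of the scalar curvature holds for $\frac12<\alpha\leq 1$ in every dimension.
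\end{abstract}

\maketitle

\section{Introduction}

A basic question about a contracting curvature flow is whether it makes every convex hypersurface round. The answer is affirmative for the mean curvature flow \cite{Huisken}, and for the flow by any power $\alpha>\frac{1}{n+2}$ of the Gaussian curvature \cite{AGN,BCD}. Here we treat the curvatures that lie between these two. Let $E_k=\binom{n}{k}^{-1}\sigma_k$ be the normalized $k$-th elementary symmetric function of the principal curvatures. We consider closed, strictly convex hypersurfaces $\Sigma_t=X(M^n,t)$ in $\mathbb{R}^{n+1}$, with outward unit normal $\nu$, such that
\begin{equation}\label{flow}
\frac{\partial}{\partial t}X=-E_k^\alpha\,\nu .
\end{equation}
We say that $\Sigma_t$ \emph{shrinks to a round point} if it contracts to a point and its rescalings about that point converge smoothly to a round sphere.

\begin{theorem}\label{main}
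Let $k\geq 2$ and $\frac1k<\alpha\leq 1$. Assume one of the following:
\begin{itemize}
\item[(i)] $n\geq 2k$ and $n>k+k^2(1-\alpha)$;
\item[(ii)] $n=3$ and $k=2$.
\end{itemize}
Then every closed, strictly convex solution of \eqref{flow} shrinks to a round point.
\end{theorem}

\begin{theorem}\label{sharp}
Let $2\leq k<n$, $0<\alpha<\frac1k$ and $\Lambda>1$. There is an ellipsoid $\Sigma_0$ such that, under \eqref{flow}, the circumradius of $\Sigma_t$ stays at least $\Lambda$ times its inradius up to the extinction time.
\end{theorem}

If $n\geq k^2$, condition (i) holds for all $\alpha\in(\frac1k,1]$. The exponent $\alpha=\frac1k$ is covered by a theorem of Andrews \cite{Andrews-pinching}. We therefore obtain:

\begin{corollary}
Let $0<\alpha\leq1$. Suppose that $k=2$ and $n\geq3$, or that $k\geq3$ and $n\geq k^2$. Then \eqref{flow} shrinks every closed, strictly convex hypersurface to a round point if and only if $\alpha\geq\frac1k$.
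\end{corollary}

The speed in \eqref{flow} is homogeneous of degree $k\alpha$. In degree one, convergence follows from pointwise pinching estimates \cite{Huisken,Chow1,Chow2,Andrews-pinching}. In higher degree, such estimates usually require a strongly pinched initial hypersurface; see Schulze \cite{Schulze} and Andrews and McCoy \cite{Andrews-McCoy}. Alessandroni and Sinestrari \cite{AS} proved convergence for powers $\alpha>\frac12$ of the scalar curvature ($k=2$) under a pinching assumption, and conjectured that the assumption can be removed. For surfaces this is a statement about the Gaussian curvature, and it is known \cite{Andrews-stones,Andrews-Chen,BCD}. Li, Wang, and Wu \cite{LWW} treated axially symmetric hypersurfaces for a range of exponents starting at $\frac1k$.

For $k=n$, the proof of convergence has two parts. An entropy produces a self-similar limit \cite{Guan-Ni,AGN}, and Brendle, Choi, and Daskalopoulos \cite{BCD} showed that this limit is round. Gao, Li, and Ma \cite{GLM} extended the second part to all $k<n$ and $\alpha\geq\frac1k$, but the first part rests on a variational structure special to the Gaussian curvature. The closest result to ours is the recent theorem of Luo, Wei, Zhang, and Zhou \cite{LWZZ}. They found an entropy for the single exponent $\alpha=1$ and proved convergence for all $2\leq k<n$. Theorem \ref{main} fills the interval between $\frac1k$ and $1$ in the stated dimensions. It does not settle the whole problem: we say nothing about $\alpha>1$, and for each $k\geq3$ the interval is not completely covered in finitely many dimensions.

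Let us describe the proof of Theorem \ref{main}. Write $F=E_k^\alpha$ and $\beta=k\alpha$, and let $\lambda$ be the smallest principal curvature. In case (i) we use the scale invariant entropy
\[
\mathcal{E}=\int_{\Sigma_t}F\,\Big(\frac{F}{\lambda}\Big)^{\frac{n-\beta}{\beta-1}}\exp\Big(\frac{k-\beta}{k(\beta-1)}\,\frac{\lambda^k}{E_k}\Big).
\]
In case (ii) we omit the exponential factor. For $\alpha=1$, and with $\lambda^{-1}$ replaced by the mean of the principal radii, this is the entropy of \cite{LWZZ}. The quantity $F/\lambda$, and the way we differentiate $\lambda$, come from \cite{BCD}.

For $\alpha<1$, the derivative of $\mathcal{E}$ contains a term $|\nabla F|^2$ of the wrong sign. The Codazzi equations do not control it where the principal curvatures are far apart. The new step is to add Andrews' Harnack inequality \cite{Andrews-Harnack}, multiplied by the weight $(\frac1\alpha-1)(1-\lambda^k/E_k)$. This removes the bad term where the hypersurface is far from umbilic, and costs nothing at umbilic points. What remains is a sum of nonpositive quadratic forms and a zeroth order term, which is negative away from umbilic points. The bound on $\mathcal{E}$ then prevents collapse, and the zeroth order term forces the limit to be round. We do not need the classification of self-similar solutions.

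Theorem \ref{sharp} is proved by comparing the slope of a hypersurface of revolution with that of an explicit curve.

\section{Preliminaries}

In Sections 2--5 we assume the hypotheses of Theorem \ref{main}. Our notation is as follows.
\begin{itemize}
\item The second fundamental form is $h$, with eigenvalues $\lambda=\lambda_1\leq\dots\leq\lambda_n$. Their sum is $H$ and their product is $K$. Pointwise computations are done in an orthonormal frame diagonalizing $h$. We write $\sigma_{m;i}$ and $\sigma_{m;ij}$ for $\sigma_m$ with the indicated eigenvalues omitted.
\item $F_i$ and $F_{ij}$ are the derivatives of $F=E_k^\alpha$ with respect to the eigenvalues. We put $\pi_i=\lambda_i\sigma_{k-1;i}/\sigma_k$. Then $F_i=\alpha F\pi_i/\lambda_i$, $\sum_i\pi_i=k$ and $\pi_1\leq\dots\leq\pi_n\leq1$. In particular $\pi_1\leq\frac kn$.
\item $\mathcal{L}=\sum_iF_i\nabla_i\nabla_i$ and $A=\sum_iF_i\lambda_i^2$. For tangent vectors we use the inner product $\langle\xi,\omega\rangle=\sum_iF_i\xi_i\omega_i$ and its norm.
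\item We use the constants
\[\beta=k\alpha,\qquad c=\frac1\alpha-1=\frac{k-\beta}{\beta},\qquad q=\frac{\beta-1}{\beta},\qquad p=\frac{n-\beta}{\beta-1},\]
and the functions
\[w=\frac F\lambda,\qquad z=\frac{\lambda^k}{E_k},\qquad Y=\frac{E_{k+1}}{\lambda E_k},\qquad \ell_j=\frac{\lambda_j}{\lambda}.\]
Note that $c\geq0$, $p\geq1$ and $0<z\leq1$.
\end{itemize}

We need two known results, valid for all $k$ and all $\alpha>0$. First, a smooth, closed, strictly convex hypersurface has a unique smooth, strictly convex evolution on a finite interval $[0,T)$, and it contracts to a point as $t\to T$ (\cite{GHL}, Theorem 1.1 and Remark 5.1(2)). Second, the Harnack inequality
\begin{equation}\label{harnack}
\partial_tF-\sum_j\lambda_j^{-1}(\nabla_jF)^2+\frac{\beta}{1+\beta}\,\frac Ft\geq0
\end{equation}
holds (\cite{Andrews-Harnack}, Theorem 5.6). Equivalently, $t^{\beta/(1+\beta)}F$ is nondecreasing in $t$ when the normal is held fixed.

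Under \eqref{flow} the area element changes at the rate $-HF$, and
\begin{align}
\partial_tF&=\mathcal{L}F+AF,\label{evF}\\
\partial_th_i^j&=\mathcal{L}h_i^j+\ddot F(\nabla_ih,\nabla^jh)+Ah_i^j-(\beta-1)Fh_i^lh_l^j,\label{evh}
\end{align}
where $\ddot F$ is the second derivative of $F$ as a function of $h$ (see \cite{AMZ}). The coefficient tensor of $F^c\mathcal{L}$ is a constant multiple of a Newton tensor, so it is divergence free. Hence
\begin{equation}\label{ibp}
\int\psi\,\mathcal{L}f=-\int\langle\nabla\psi-c\,\psi\,\nabla\log F,\nabla f\rangle.
\end{equation}

\begin{lemma}\label{algebra}
For each $j$ we have
\begin{align}
(1+c)A&=HF-(n-k)YF\lambda,\label{a1}\\
Y-1&\geq\tfrac1k(1-z),\label{a2}\\
z(\ell_j-1)&\leq\tfrac nk(1-z),\label{a3}\\
\pi_j^{-1}-1&\geq\tfrac{n-k}{k\ell_j}.\label{a4}
\end{align}
\end{lemma}

\textbf{Proof.}
The identity $\sum_i\lambda_i^2\sigma_{k-1;i}=H\sigma_k-(k+1)\sigma_{k+1}$ gives \eqref{a1}. For the inequalities, scale so that $\lambda=1$. Then $E_m=\sum_i\binom mi e_i$, where $e_i=E_i(\lambda_1-1,\dots,\lambda_n-1)\geq0$ and $e_0=1$. Since $\binom{k+1}{i}\geq\frac{k+1}{k}\binom ki$ for $i\geq1$, we get $E_{k+1}-E_k\geq\frac1k(E_k-1)$, which is \eqref{a2}. The bound $E_k\geq1+ke_1\geq1+\frac kn(\ell_j-1)$ gives \eqref{a3}. Finally, $\pi_j^{-1}-1=\sigma_{k;j}/(\lambda_j\sigma_{k-1;j})$ and $k\sigma_{k;j}\geq(n-k)\sigma_{k-1;j}$, which gives \eqref{a4}.\\

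\begin{proposition}\label{evw}
Let $\varphi$ be smooth near $(\bar p,\bar t)$, with $\varphi\leq\lambda$ for $t\leq\bar t$ and $\varphi=\lambda$ at $(\bar p,\bar t)$. At this point, let $\mu$ be the multiplicity of $\lambda$, and put
\[x=\nabla\log F,\qquad \xi=\nabla\log\varphi,\qquad\omega=x-\xi,\qquad\eta_l=\nabla_1h_{ll}.\]
Then $\eta_1=\lambda\xi_1$, $\eta_l=\xi_l=0$ for $2\leq l\leq\mu$, and
\begin{equation}\label{logw}
(\partial_t-\mathcal{L})\log\frac F\varphi\leq2\langle x,\omega\rangle-|\omega|^2+(\beta-1)F\lambda-\sum_jF_j\gamma_j.
\end{equation}
Here $\gamma_j=0$ for $2\leq j\leq\mu$, $\gamma_j=\frac{2\xi_j^2}{\ell_j-1}$ for $j>\mu$, and
\begin{equation}\label{gamma1}
\gamma_1=\frac1{\lambda F_1}\Big(\sum_{i,l}F_{il}\eta_i\eta_l+2\sum_{l>\mu}\frac{F_l\eta_l^2}{\lambda_l-\lambda}\Big)\geq\frac n\beta x_1^2-\xi_1^2.
\end{equation}
\end{proposition}

\textbf{Proof.}
By Lemma 5 of \cite{BCD}, we have $\nabla_ih_{lm}=\nabla_i\varphi\,\delta_{lm}$ for $l,m\leq\mu$, and
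\[\nabla_i\nabla_i\varphi\leq\nabla_i\nabla_ih_{11}-2\sum_{l>\mu}\frac{(\nabla_ih_{1l})^2}{\lambda_l-\lambda}.\]
The first fact and the Codazzi equations give the claims about $\eta_l$ and $\xi_l$. Moreover $\partial_t\varphi\geq\partial_th_1^1$. By \eqref{evh},
\[(\partial_t-\mathcal{L})\varphi\geq A\lambda-(\beta-1)F\lambda^2+\Gamma,\]
where
\[\Gamma=\ddot F(\nabla_1h,\nabla_1h)+2\sum_i\sum_{l>\mu}\frac{F_i(\nabla_1h_{il})^2}{\lambda_l-\lambda}.\]
Put $G_{il}=\alpha F\sigma_{k-2;il}/\sigma_k$ for $i\neq l$. Then $F_i-F_l=(\lambda_l-\lambda_i)G_{il}$, $F_i\geq\lambda_lG_{il}$, and
\[\ddot F(\nabla_1h,\nabla_1h)=\sum_{i,l}F_{il}\eta_i\eta_l-2\sum_{i<l}G_{il}(\nabla_1h_{il})^2.\]
We collect the terms of $\Gamma$ containing $\nabla_1h_{il}$ with $i<l$. If $\mu<i$, their sum is nonnegative because $G_{il}\leq F_i/\lambda_l$. If $i\leq\mu$, then $\nabla_1h_{il}=\nabla_lh_{1i}$ vanishes unless $i=1$ and $l>\mu$. In that case it equals $\lambda\xi_l$, and its square has the coefficient $\frac{2F_1}{\lambda_l-\lambda}-2G_{1l}=\frac{2F_l}{\lambda_l-\lambda}$. Thus $\Gamma\geq\lambda\sum_jF_j\gamma_j$. Together with \eqref{evF} and $|x|^2-|\xi|^2=2\langle x,\omega\rangle-|\omega|^2$, this proves \eqref{logw}.

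It remains to estimate $\gamma_1$. Put $\zeta_l=\eta_l/\lambda_l$, so that $x_1=\alpha\sum_l\pi_l\zeta_l$. Let $I$ run over the $k$-element subsets of $\{1,\dots,n\}$, and let $\lambda_I=\prod_{l\in I}\lambda_l$. By the Cauchy--Schwarz inequality,
\[\frac{1}{\sigma_k}\sum_{i\neq l}\sigma_{k-2;il}\,\eta_i\eta_l=\sum_I\frac{\lambda_I}{\sigma_k}\Big[\Big(\sum_{l\in I}\zeta_l\Big)^2-\sum_{l\in I}\zeta_l^2\Big]\geq\frac{x_1^2}{\alpha^2}-\sum_l\pi_l\zeta_l^2.\]
Hence $\sum_{i,l}F_{il}\eta_i\eta_l\geq F(x_1^2-\alpha\sum_l\pi_l\zeta_l^2)$. The terms with $l>\mu$ are absorbed by $\frac{2F_l\eta_l^2}{\lambda_l-\lambda}\geq2\alpha F\pi_l\zeta_l^2$. Therefore $\gamma_1\geq\frac{x_1^2}{\alpha\pi_1}-\xi_1^2$, and $\alpha\pi_1\leq\frac\beta n$ completes the proof.\\

The function $\lambda$ is locally semiconcave in space and time, since it is the minimum of a smooth compact family of functions. By Alexandrov's theorem it has a second order Taylor expansion almost everywhere. At such a point we may take $\varphi$ to be the Taylor polynomial minus an arbitrarily small quadratic form. So Proposition \ref{evw} holds almost everywhere with $\varphi=\lambda$. From now on $\xi=\nabla\log\lambda$ and $\omega=\nabla\log w$.

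Put $\delta=1$ in case (i) and $\delta=0$ in case (ii). We define
\[\mathcal{E}(t)=\int_{\Sigma_t}m,\qquad m=F\,w^p\exp\Big(\frac{\delta cz}{kq}\Big),\qquad P=p-\frac{\delta cz}{q}.\]
Note that $P\geq\frac{n-k}{\beta-1}>0$.

\begin{proposition}\label{derivative}
The function $\mathcal{E}$ is locally Lipschitz, and for almost every $t$
\begin{equation}\label{dE}
\frac{d}{dt}\mathcal{E}\leq\frac ct\,\mathcal{E}-\int_{\Sigma_t}m\Big(F\lambda Z+\sum_jF_jQ_j\Big),
\end{equation}
where
\[Q_j=P(P+1)\omega_j^2+P\gamma_j+c(1+c)(1-z)(\pi_j^{-1}-1)x_j^2+czN_j.\]
If $\delta=1$, then
\[Z=(n-k)(Y-1)-(k-\beta)(1-z),\qquad N_j=(P-k)x_j\omega_j+\frac kq\,\omega_j^2.\]
If $\delta=0$, then
\[Z=(n-k)(Y-1)-(k-\beta)+\frac{czA}{F\lambda},\qquad N_j=-(P-k)x_j\omega_j-(1+kq)x_j^2.\]
\end{proposition}

\textbf{Proof.}
The integrand $m$ is locally Lipschitz, hence so is $\mathcal{E}$. Since $\log z=kq\log F-k\log w$, we have
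\[\nabla z=kz(qx-\omega),\qquad d\log m=R\,d\log F+P\,d\log w,\qquad R=1+\delta cz.\]
Divide \eqref{harnack} by $F$, multiply by $c(1-z)m\geq0$, and add the integral to $\frac{d}{dt}\mathcal{E}$. With $\tilde R=R+c(1-z)=1+c-(1-\delta)cz$, this gives
\begin{align*}
\frac{d}{dt}\mathcal{E}-\frac ct\,\mathcal{E}\leq\int m\Big[&\tilde R\,\partial_t\log F+P\,\partial_t\log w-HF\\
&-c(1+c)(1-z)\sum_jF_j\pi_j^{-1}x_j^2\Big].
\end{align*}
By \eqref{evF} and \eqref{ibp},
\[\int m\tilde R\,\partial_t\log F=\int m\Big[\tilde RA+\tilde R(1+c-R)|x|^2-\tilde RP\langle x,\omega\rangle-\langle\nabla\tilde R,x\rangle\Big].\]
The distributional Hessian of $\log w$ is a measure whose singular part is nonnegative. Since $mP\geq0$, we may combine \eqref{logw} with \eqref{ibp} to obtain
\begin{align*}
\int mP\,\partial_t\log w\leq\int m\Big[&P(\beta-1)F\lambda-P\sum_jF_j\gamma_j-P(P+1)|\omega|^2\\
&+P(2+c-R)\langle x,\omega\rangle-\langle\nabla P,\omega\rangle\Big].
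\end{align*}
By \eqref{a1}, the zeroth order terms $\tilde RA-HF+P(\beta-1)F\lambda$ add up to $-F\lambda Z$. The gradient terms add up to $-\sum_jF_jQ_j$, by the identities
\begin{align*}
\tilde R(1+c-R)&=c(1+c)(1-z)+(1-\delta)cz,\\
2+c-R-\tilde R&=(1-2\delta)cz,\\
-\langle\nabla\tilde R,x\rangle-\langle\nabla P,\omega\rangle&=ckz\,\big\langle qx-\omega,\,(1-\delta)x+\tfrac{\delta}{q}\,\omega\big\rangle.
\end{align*}
This proves \eqref{dE}.

\section{Monotonicity of the entropy: The case $n\geq2k$}

\begin{theorem}\label{mono1}
In case (i), we have $Q_j\geq0$ for all $j$, and $Z\geq\varepsilon_0(1-z)$ for a constant $\varepsilon_0=\varepsilon_0(n,k,\alpha)>0$.
\end{theorem}

\textbf{Proof.}
The hypothesis says that $n-k>k(k-\beta)$. By \eqref{a2}, the bound for $Z$ holds with $\varepsilon_0=\frac{n-k}{k}-(k-\beta)>0$.

From $P\geq\frac{n-k}{\beta-1}$, $n\geq 2k$ and $1<\beta\leq k$ we obtain
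\begin{equation}\label{P}
\beta P\geq k,\qquad P+1\geq\frac nk,\qquad c^2\leq ck\leq\frac{n-k}{\beta}\leq P.
\end{equation}
We fix $j$ and drop it from the notation.

Suppose first that $j\geq2$ and $x\omega\geq0$. As $q<1$, we have $N\geq-k\omega(x-\omega)=-k\omega\xi$. If $j\leq\mu$, then $\xi=0$, so $Q\geq0$. If $j>\mu$, then \eqref{P} gives
\[Q\geq P\Big[(P+1)\omega^2+\frac{2}{\ell-1}\,\xi^2-z|\omega\xi|\Big].\]
This is nonnegative, because $z^2(\ell-1)\leq\frac nk\leq P+1$ by \eqref{a3}.

Suppose next that $j\geq2$ and $x\omega<0$. Then $\xi^2\geq x^2>0$, so $j>\mu$. Also $N\geq Px\omega$, and $P^2\omega^2+czPx\omega\geq-\frac14c^2z^2x^2$. Thus
\[Q\geq\Big[\frac{2P}{\ell-1}+c^2(1-z)(\pi_j^{-1}-1)-\frac{c^2z^2}{4}\Big]x^2.\]
If $\ell\leq2$, the first term dominates the last, since $c^2\leq P$. If $\ell\geq2$, the second term does, since \eqref{a3} and \eqref{a4} give
\[(1-z)(\pi_j^{-1}-1)\geq z\,\frac{n-k}{n}\,\frac{\ell-1}{\ell}\geq\frac z4.\]

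Finally, let $j=1$. By \eqref{gamma1} and $\xi=x-\omega$,
\[Q\geq P^2\omega^2+\big(2P+cz(P-k)\big)x\omega+P\,\frac{n-\beta}{\beta}\,x^2.\]
By \eqref{P}, the middle coefficient lies between $P$ and $(2+c)P$. The form is therefore nonnegative provided that $4P\frac{n-\beta}{\beta}\geq(2+c)^2$, that is, $4\beta P(n-\beta)\geq(k+\beta)^2$. Here the left side is at least $4k^2$ and the right side is at most $4k^2$. The proof is complete.

\section{Monotonicity of the entropy: The case $n=3$, $k=2$}

In this case $\delta=0$ and $P=\frac{3-\beta}{\beta-1}\geq1$. We will use
\begin{equation}\label{P3}
c=\frac{P-1}{P+3},\qquad c\alpha=1-\alpha=\frac{P-1}{2(P+1)},\qquad c(1+2q)=1-4q^2.
\end{equation}
At a given point we scale so that the principal curvatures are $1\leq a\leq b$. Put $S=a+b$ and $\sigma=\sigma_2=S+ab$. We first improve \eqref{gamma1}.

\begin{lemma}\label{better}
With $v=x_1/\alpha$, we have $\gamma_1\geq v^2+2v\omega_1$.
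\end{lemma}

\textbf{Proof.}
Below, a term with denominator $a-1$ or $b-1$ is omitted if that denominator vanishes; the corresponding $\eta_l$ is then zero. By definition,
\[S\gamma_1=2\xi_1(\eta_2+\eta_3)+2\eta_2\eta_3+2\,\frac{1+b}{a-1}\,\eta_2^2+2\,\frac{1+a}{b-1}\,\eta_3^2-(1-\alpha)\sigma v^2.\]
Eliminating $\xi_1$ by means of $\sigma v=S\xi_1+(1+b)\eta_2+(1+a)\eta_3$, we find
\[S(\gamma_1+2v\xi_1)=(1+\alpha)\sigma v^2+\frac2S\,J,\]
where
\[J=\frac{(1+b)^2}{a-1}\,\eta_2^2+\frac{(1+a)^2}{b-1}\,\eta_3^2-2\eta_2\eta_3-v(b^2\eta_2+a^2\eta_3).\]
Since $2\eta_2\eta_3\leq\frac{b-1}{a-1}\eta_2^2+\frac{a-1}{b-1}\eta_3^2$, we get
\begin{align*}
J&\geq b^2\Big(\frac{\eta_2^2}{a-1}-v\eta_2\Big)+a^2\Big(\frac{\eta_3^2}{b-1}-v\eta_3\Big)\\
&\geq-\frac{v^2}{4}\,(abS-a^2-b^2)\geq-\frac S8\,(2ab-S)\,v^2.
\end{align*}
Using $2ab\geq S$, we conclude that
\[S(\gamma_1+2v\xi_1)\geq\big[(\tfrac54+\alpha)S+(\tfrac12+\alpha)ab\big]v^2\geq\tfrac32(1+\alpha)Sv^2.\]
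As $\xi_1=\alpha v-\omega_1$, this gives $\gamma_1\geq\frac{3-\alpha}{2}v^2+2v\omega_1$, and $\alpha\leq1$ proves the lemma.\\

\begin{theorem}\label{mono2}
In case (ii), we have $Q_j\geq0$ for all $j$, and $Z\geq\frac{\beta-1}{2}(1-z)$.
\end{theorem}

\textbf{Proof.}
We have $z=3/\sigma$ and $Y=3ab/\sigma$, so $z(H-Y)=2-(1+z)(Y-1)$. By \eqref{a1}, $cA/F=(1-\alpha)(H-Y)$. Therefore
\[Z=(Y-1)\big[1-(1-\alpha)(1+z)\big]\geq(\beta-1)(Y-1),\]
and \eqref{a2} gives the bound for $Z$.

Fix $j$, drop it from the notation, and put $D=P(P+1)\omega^2+P\gamma$. It suffices to show that
\begin{equation}\label{goal}
cz\,|P-2|\,|x\omega|+cz(1+2q)\,x^2\leq D.
\end{equation}

Let $j\geq2$. Then $x=\omega+\xi$ and $\xi^2=\frac{\ell-1}{2}\gamma$. The Cauchy--Schwarz inequality and \eqref{a3} give
\[zx^2\leq z\Big(\frac1{P(P+1)}+\frac{\ell-1}{2P}\Big)D\leq\frac{3}{4P}\,D.\]
Also $\omega^2\leq\frac{1}{2P}D$, and so $z|x\omega|\leq\frac1PD$. By \eqref{P3}, $c|P-2|\leq P-1$ and $c(1+2q)\leq1$. So the left side of \eqref{goal} is at most $(\frac{P-1}{P}+\frac3{4P})D\leq D$.

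Let $j=1$. Lemma \ref{better} gives $D\geq P(v+\omega)^2+P^2\omega^2$. Hence $v^2\leq\frac{P+1}{P^2}D$ and $|v\omega|\leq\frac{\sqrt{P+1}}{P^2}D$. Recall that $x=\alpha v$, and note that $\alpha(1+2q)=3\alpha-1\leq2$. By \eqref{P3}, the left side of \eqref{goal} is at most
\[\Big(\frac{(P-1)|P-2|}{2P^2\sqrt{P+1}}+\frac{P-1}{P^2}\Big)D\leq\Big(\frac12+\frac14\Big)D.\]
This proves the theorem.

\section{Proof of Theorem \ref{main}}

We put the origin at the limit point, and consider times $t\in[\frac T2,T)$. Constants $C$ may depend on the solution, but not on $t$. By Proposition \ref{derivative} and Theorems \ref{mono1} and \ref{mono2}, the function $t^{-c}\mathcal{E}$ is nonincreasing, and
\begin{equation}\label{bounds}
\int_{\Sigma_t}Fw^p\leq C,\qquad\int_{T/2}^T\int_{\Sigma_t}(1-z)F^3w^{p-1}\,dt<\infty.
\end{equation}
Let $\varrho(t)=((1+\beta)(T-t))^{\frac1{1+\beta}}$ be the radius of the sphere that becomes extinct at time $T$. By the comparison principle, $\varrho(t)$ lies between the inradius and the circumradius of $\Sigma_t$. Let $u(\cdot,t)$ be the support function of $\Sigma_t$, so that $\partial_tu=-F$ at a fixed normal.

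\medskip
\emph{Step 1: The diameter is at most $C\varrho$.} Put $\gamma=\frac{pk}{n-k+p}$. Then $1\leq\gamma<n$, because $p\geq\frac{n-k}{k-1}$. Since $Fw^p=E_k^{(n+p)/k}\lambda^{-p}$, H\"older's inequality and \eqref{bounds} give
\[\int E_k\leq C\Big(\int\lambda^\gamma\Big)^{\frac{n-k+p}{n+p}}\leq C\Big(\int K^{\gamma/n}\Big)^{\frac{n-k+p}{n+p}}.\]
Let $V$ be the enclosed volume. We have $\int K=|S^n|$, and $\int K^{\frac1{n+2}}\leq CV^{\frac n{n+2}}$ by the affine isoperimetric inequality (see \cite{Schneider}). Interpolation gives $\int K^{\gamma/n}\leq CV^{\frac{n-\gamma}{n+1}}$. Consequently,
\[\int E_k\leq CV^{\frac{n-k}{n+1}}.\]
Let $a_1\geq\dots\geq a_{n+1}$ be the semi-axes of the John ellipsoid of the enclosed body. The left side is a constant multiple of the $(n-k)$-th intrinsic volume, so it is at least $C^{-1}a_1\cdots a_{n-k}$. Also $V\leq Ca_1\cdots a_{n+1}$. It follows that $\prod_{i\leq n-k<l}(a_i/a_l)\leq C$. Every factor is at least $1$, so $a_1\leq Ca_{n+1}\leq C\varrho$.

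\medskip
\emph{Step 2: Upper bounds for $F$ and $w$.} By the Harnack inequality,
\[\tfrac12(T-t)F(\nu,t)\leq\int_t^TF(\nu,s)\,ds=u(\nu,t)\leq C\varrho.\]
Hence $F\leq C\varrho^{-\beta}$. We claim that $w<W:=C_1\varrho^{1-\beta}$ if $C_1$ is large. If not, apply Proposition \ref{evw} with $\varphi=F/W$ at a point where equality first occurs. There $\omega=0$ and $\xi=x$, so all $\gamma_j$ are nonnegative. Then \eqref{logw} gives $W'\leq(\beta-1)F^2$. Since $W'=C_1(\beta-1)\varrho^{-2\beta}$, this is impossible for large $C_1$.

\medskip
\emph{Step 3: Uniform convergence.} Put $\tilde\Sigma=\varrho^{-1}\Sigma_t$ and $\tau=-\log\varrho$, and mark quantities on $\tilde\Sigma$ with a tilde. Then
\begin{equation}\label{normalized}
\partial_\tau\tilde u=\tilde u-\tilde F.
\end{equation}
By Steps 1 and 2, $\tilde u$ is bounded and uniformly Lipschitz in $\tau$. Put $f=E_k^{1/k}\geq\lambda$. Since $p\geq1$, we have $F^3w^{p-1}\geq f^{n+1+\beta}$. So \eqref{bounds} implies
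\[\int^\infty\mathcal{D}(\tau)\,d\tau<\infty,\qquad\mathcal{D}=\int_{\tilde\Sigma}(1-z)\tilde f^{\,n+1+\beta}.\]
By \eqref{a3} we have $1-\ell_n^{-1}\leq\frac nk(1-z)$. Moreover $K/\lambda\leq nE_{n-1}\leq nf^{n-1}$ by Maclaurin's inequality, as $k\leq n-1$. Changing variables by the Gauss map and using H\"older's inequality, we obtain
\begin{equation}\label{umbilic}
\int_{S^n}(\tilde\lambda_1^{-1}-\tilde\lambda_n^{-1})\leq C\int_{\tilde\Sigma}(1-z)\tilde f^{\,n-1}\leq C\,\mathcal{D}^{\frac{n-1}{n+1+\beta}}.
\end{equation}
The $\tilde\lambda_i^{-1}$ are the eigenvalues of $\nabla^2\tilde u+\tilde ug$ on the round sphere $(S^n,g)$. So \eqref{umbilic} bounds the $L^1$ norm of the trace-free Hessian of $\tilde u$.

Let $\tau_i\to\infty$. There are times $\tau_i'$ with $\tau_i'-\tau_i\to0$ and $\mathcal{D}(\tau_i')\to0$. After passing to a subsequence, $\tilde u(\cdot,\tau_i)$ and $\tilde u(\cdot,\tau_i')$ converge uniformly to the same support function. Its trace-free Hessian vanishes in the sense of distributions, so it is the support function of a ball. This ball has radius $1$, by the comparison with $\varrho$ noted above. Let $x_0$ be its center. For any $\varepsilon>0$ and large $i$, the hypersurface $\tilde\Sigma_{\tau_i}$ lies in the ball $B_{1+\varepsilon}(x_0)$. Under the flow this ball still contains the origin at the extinction time of $\tilde\Sigma_{\tau_i}$. Hence $|x_0|^{1+\beta}\leq(1+\varepsilon)^{1+\beta}-1$, and so $x_0=0$. Thus $\tilde u\to1$ uniformly as $\tau\to\infty$.

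\medskip
\emph{Step 4: Smooth convergence.} For $t$ close to $T$, choose $t_0<t$ with $\varrho(t_0)=2\varrho(t)$. By Step 3 and the Harnack inequality,
\[\tfrac12\varrho(t)\leq u(\nu,t_0)-u(\nu,t)\leq2(t-t_0)F(\nu,t).\]
Hence $\tilde F\geq C^{-1}$. Step 2 now gives $\tilde\lambda_1=\tilde F/\tilde w\geq C^{-1}$, and $E_k\geq\frac kn\lambda_n\lambda_1^{k-1}$ gives $\tilde\lambda_n\leq C$. So \eqref{normalized} is uniformly parabolic. It is also concave in $\nabla^2\tilde u$, because $E_k^{-1/k}$ is a concave function of the principal radii and $s\mapsto-s^{-\beta}$ is increasing and concave. Krylov's estimates \cite{Krylov} and Schauder theory bound all derivatives of $\tilde u$. By interpolation, $\tilde u\to1$ in $C^\infty$. This proves Theorem \ref{main}.

\section{Proof of Theorem \ref{sharp}}

We now assume $2\leq k<n$ and $\beta=k\alpha<1$. We consider hypersurfaces of revolution about the $y$-axis, and write $r$ for the distance to the axis. Fix $a>0$ with $\beta(1+6a)<1$ and $2ak\leq1$. For $\varepsilon>0$, define a profile curve $\Gamma$ with arclength parameter $s\in[0,s_*]$ by
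\[\theta=\varepsilon se^{as^2},\qquad r'=-\sin\theta,\qquad y'=\cos\theta,\qquad r(0)=1,\qquad y(0)=0,\]
where $\theta(s_*)=\frac\pi2$. Both $1-r$ and $s-y$ lie between $0$ and $\int_0^s\theta\leq\theta\min\{s,\frac1{2as}\}$. Therefore, as $\varepsilon\to0$, we have $s_*\to\infty$, while $r\to1$ and $y/s\to1$ uniformly.

The normal of $\Gamma$ is $(\cos\theta,\sin\theta)$ and its support function is $u=r\cos\theta+y\sin\theta$. The principal curvatures of the associated hypersurface are $\kappa=\theta'$ and, with multiplicity $n-1$, $\rho=\cos\theta/r$.

\begin{lemma}\label{barrier}
If $\varepsilon$ is small, then $(\log(F/u))'<0$ on $(0,s_*)$.
\end{lemma}

\textbf{Proof.}
Put $\eta=\frac{k\kappa}{(n-k)\rho+k\kappa}\leq1$. Since $\rho'=\rho(\rho-\kappa)\tan\theta$, the derivative in question is
\[D=\alpha(k-\eta)(\rho-\kappa)\tan\theta+\alpha\eta\,\frac{\kappa'}{\kappa}-\kappa\,\frac{y\cos\theta-r\sin\theta}{u},\]
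where
\[\kappa=\theta\,\frac{1+2as^2}{s},\qquad\frac{\kappa'}{\kappa}=2as\,\frac{3+2as^2}{1+2as^2}.\]
Suppose that $D\geq0$ at some point $s$ for a sequence $\varepsilon\to0$. After passing to a subsequence, one of three cases occurs.

If $s$ stays bounded, then $\theta,\kappa\to0$ and $\rho,u\to1$. Using $\theta\leq\kappa s$, we get
\[\limsup\frac{D}{\kappa s}\leq\beta+6a\beta-1<0.\]

In the other two cases $s\to\infty$. Then $\kappa\sim2as\theta$ and $\kappa'/\kappa\sim2as$, while $\rho\tan\theta=O(\theta)$ and $k-\eta\geq1$. If $\theta\to0$, put $g=\frac{s\theta}{1+s\theta}$. We have $\eta\leq(1+o(1))g$, because $2ak\leq1$, and $\theta/s=o(g)$. Hence $\frac{D}{2as}\leq(\alpha-1+o(1))g<0$.

If $\theta\to\theta_0\in(0,\frac\pi2]$, then
\[\limsup\frac{D}{2as}\leq\alpha-\alpha\theta_0\tan\theta_0-\theta_0\cot\theta_0\leq\alpha\Big(1-\frac{2\theta_0}{\sin2\theta_0}\Big)<0,\]
where the bounds are $-\infty$ if $\theta_0=\frac\pi2$. Each case is a contradiction.\\

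Fix $\varepsilon$ so small that Lemma \ref{barrier} applies, $r(s_*)>0$ and $y(s_*)\geq\Lambda$. Use the polar angle $\varphi=\arctan(y/r)$. Since $u>0$, the curve $\Gamma$ is a graph $\log|X|=\phi_0(\varphi)$ over an interval $[0,\varphi_*]$ with $\varphi_*<\frac\pi2$. Let $\Sigma_0$ be the ellipsoid $r^2+y^2/L^2=1$. Its evolution keeps the rotation and reflection symmetries, and has a profile $\log|X|=\phi(\varphi,t)$. From now on primes denote derivatives in $\varphi$. The flow reads
\[\partial_t\phi=-\frac Fu=-e^{-(1+\beta)\phi}\,G(\varphi,\phi',\phi''),\]
where $G$ is smooth on strictly convex jets and decreasing in $\phi''$.

Put $\psi=\phi'-\phi_0'$. A polar graph with normal angle $\theta$ has $\phi'=\tan(\varphi-\theta)$. On $\Gamma$ the ratio $\theta/\varphi$ has a positive lower bound, while on $\Sigma_0$ we have $\tan\theta=L^{-2}\tan\varphi$. So $\psi(\cdot,0)\geq0$ if $L$ is large. At all times $\psi(0,t)=0$ by symmetry. Also $\psi(\varphi_*,t)>0$, since at $\varphi_*$ the normal angle of $\Gamma$ is $\frac\pi2$ and that of $\Sigma_t$ is smaller.

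We claim that $\psi\geq0$ for all $t<T$. Fix $t_1<T$, a large constant $C_1$, and then a small $\delta>0$. Suppose that $\psi+\delta e^{C_1t}$ vanishes for the first time at some $t\leq t_1$. This happens at an interior point, where
\[\phi'=\phi_0'-\delta e^{C_1t},\qquad\phi''=\phi_0'',\qquad\phi'''\geq\phi_0''',\qquad\partial_t\psi\leq-C_1\delta e^{C_1t}.\]
Differentiate the flow equation in $\varphi$ and replace $\phi'''$ by $\phi_0'''$, which does not increase the right side. The result differs from $-e^{(1+\beta)(\phi_0-\phi)}(F/u)'|_\Gamma$ by at most $C\delta e^{C_1t}$. Here $C$ is independent of $C_1$ and $\delta$, because the jets of $\phi$ for $t\leq t_1$ lie in a compact set of strictly convex jets. By Lemma \ref{barrier}, $\partial_t\psi\geq-C\delta e^{C_1t}$. This is a contradiction if $C_1>C$. Letting $\delta\to0$ proves the claim.

Integrating in $\varphi$ gives $\phi(\varphi_*,t)-\phi(0,t)\geq\phi_0(\varphi_*)\geq\log\Lambda$. As $\Sigma_t$ is symmetric about the origin, its circumradius is at least $e^{\phi(\varphi_*,t)}$ and its inradius is at most $e^{\phi(0,t)}$. This proves Theorem \ref{sharp}.

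\begin{thebibliography}{99}

\bibitem{AS} R.~Alessandroni and C.~Sinestrari, \textit{Evolution of hypersurfaces by powers of the scalar curvature}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 9 (2010), 541--571.

\bibitem{Andrews-Harnack} B.~Andrews, \textit{Harnack inequalities for evolving hypersurfaces}, Math. Z. 217 (1994), 179--197.

\bibitem{Andrews-stones} B.~Andrews, \textit{Gauss curvature flow: the fate of the rolling stones}, Invent. Math. 138 (1999), 151--161.

\bibitem{Andrews-pinching} B.~Andrews, \textit{Pinching estimates and motion of hypersurfaces by curvature functions}, J. Reine Angew. Math. 608 (2007), 17--33.

\bibitem{Andrews-Chen} B.~Andrews and X.~Chen, \textit{Surfaces moving by powers of Gauss curvature}, Pure Appl. Math. Q. 8 (2012), 825--834.

\bibitem{AGN} B.~Andrews, P.~Guan, and L.~Ni, \textit{Flow by powers of the Gauss curvature}, Adv. Math. 299 (2016), 174--201.

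\bibitem{Andrews-McCoy} B.~Andrews and J.~McCoy, \textit{Convex hypersurfaces with pinched principal curvatures and flow of convex hypersurfaces by high powers of curvature}, Trans. Amer. Math. Soc. 364 (2012), 3427--3447.

\bibitem{AMZ} B.~Andrews, J.~McCoy, and Y.~Zheng, \textit{Contracting convex hypersurfaces by curvature}, Calc. Var. Partial Differential Equations 47 (2013), 611--665.

\bibitem{BCD} S.~Brendle, K.~Choi, and P.~Daskalopoulos, \textit{Asymptotic behavior of flows by powers of the Gaussian curvature}, Acta Math. 219 (2017), 1--16.

\bibitem{Chow1} B.~Chow, \textit{Deforming convex hypersurfaces by the $n$th root of the Gaussian curvature}, J. Differential Geom. 22 (1985), 117--138.

\bibitem{Chow2} B.~Chow, \textit{Deforming convex hypersurfaces by the square root of the scalar curvature}, Invent. Math. 87 (1987), 63--82.

\bibitem{GLM} S.~Gao, H.~Li, and H.~Ma, \textit{Uniqueness of closed self-similar solutions to $\sigma_k^\alpha$-curvature flow}, NoDEA Nonlinear Differential Equations Appl. 25 (2018).

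\bibitem{GHL} P.~Guan, J.~Huang, and J.~Liu, \textit{Non-homogeneous fully nonlinear contracting flows of convex hypersurfaces}, Adv. Nonlinear Stud. 24 (2024).

\bibitem{Guan-Ni} P.~Guan and L.~Ni, \textit{Entropy and a convergence theorem for Gauss curvature flow in high dimension}, J. Eur. Math. Soc. 19 (2017), 3735--3761.

\bibitem{Huisken} G.~Huisken, \textit{Flow by mean curvature of convex surfaces into spheres}, J. Differential Geom. 20 (1984), 237--266.

\bibitem{Krylov} N.~V.~Krylov, \textit{Nonlinear elliptic and parabolic equations of the second order}, Reidel, Dordrecht, 1987.

\bibitem{LWW} H.~Li, X.~Wang, and J.~Wu, \textit{Contracting axially symmetric hypersurfaces by powers of the $\sigma_k$-curvature}, J. Geom. Anal. 31 (2021).

\bibitem{LWZZ} T.~Luo, Y.~Wei, R.~Zhang, and R.~Zhou, \textit{Entropy and round-point convergence for the $\sigma_k$-curvature flow}, arXiv:2611.03249.

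\bibitem{Schneider} R.~Schneider, \textit{Convex bodies: the Brunn--Minkowski theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem{Schulze} F.~Schulze, \textit{Convexity estimates for flows by powers of the mean curvature}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 5 (2006), 261--277.

\end{thebibliography}

\end{document}
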